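\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\me}{\widetilde\alpha}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\lct}{lct}

\title[Homaloidal hypersurfaces]{Homaloidal hypersurfaces, Hodge filtrations\\ and the size of the singular locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

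\section*{Introduction}

A hypersurface in $\PP^n$ is called \emph{homaloidal} when the partial derivatives of its equation define a birational map. Smooth quadrics, coordinate simplices and generic determinants are the classical examples, and the theory of prehomogeneous vector spaces supplies many more; see [EKP]. Beyond degree two, the known examples are very singular. Dolgachev [Do] classified the reduced homaloidal plane curves. Dimca and Papadima [DP] computed the degree of the gradient map as an Euler characteristic, and conjectured that a homaloidal hypersurface of degree $d\geq3$ in $\PP^n$, $n\geq3$, has nonisolated singularities. This was proved by Huh [Hu2]. The resulting lower bound for the dimension of the singular locus is $1$, however large $n$ may be.

In this paper we show that this dimension grows linearly with $n$. By Theorem~1 and Corollary~2, the singular locus of a homaloidal hypersurface of degree $d\geq3$ has dimension at least $n/4-1$. When $d>n+1$ it has dimension at least $n/2-1$, and this is optimal for every odd $n\geq 3$. Nothing is assumed about the nature of the singularities, and there is a similar bound for gradient maps of any positive degree.

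Theorem~3 measures how bad the singularities must be. It bounds the minimal exponent of a homaloidal hypersurface by $(n+d-1)/(2d-2)$. For every $d$, this value is attained for infinitely many $n$. One consequence concerns the inequality $d\leq n+1$, which holds for Dolgachev's curves and for homaloidal hyperplane arrangements, but was disproved in general by Ciliberto, Russo and Simis [CRS]. Corollary~4 shows that it does hold whenever the log canonical threshold exceeds $1/2$.

The proofs start from the formula of [DP], which identifies the degree of the gradient map of $h$ with the dimension of a cohomology group twisted by a generic power $h^{-\beta}$. As the hyperplane at infinity moves, these groups form an irreducible variation of Hodge structure, the Fourier transform of $h^{-\beta}$. If its rank is small, then all its Hodge types lie close to the middle. On the other hand, mild singularities produce a nonzero class far from the middle. Comparing the two estimates gives both theorems.

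We do not obtain the best constant in Theorem~1 when $d$ is small compared with $n$. For cubics, we show that the least asymptotic value of $(\dim\Sing V)/n$ lies between $1/4$ and $1/3$; see the end of Section~5.

\section{The main results}

Throughout the paper, $h\in\C[x_0,\dots,x_n]$ is a reduced homogeneous polynomial of degree $d\geq3$, with $n\geq1$, and $V\subset\PP^n$ is the hypersurface $h=0$. The \emph{polar degree} $\pol(V)$ is the degree of the rational map
\[
\grad(h)\colon\PP^n\dashrightarrow\PP^n,\qquad
x\mapsto\Bigl(\frac{\partial h}{\partial x_0}(x):\cdots:\frac{\partial h}{\partial x_n}(x)\Bigr).
\]
It is zero exactly when the Hessian determinant of $h$ vanishes identically, and $V$ is homaloidal when $\pol(V)=1$. The assumption that $h$ is reduced costs nothing, since the degree of $\grad(h)$ depends only on the set $V$, by [DP, Cor.~2]. We put $\dim\emptyset=-1$.

\begin{theorem}
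Assume that $\pol(V)>0$, and let $m=n-1-\dim\Sing V$ be the codimension of the singular locus in $V$. Then
\[
\pol(V)\geq 2m-\Bigl\lfloor\frac{2m}{d}\Bigr\rfloor-n+1.
\]
In particular, if $V$ is homaloidal, then
\[
\dim\Sing V\geq\frac{d-2}{2d-2}\,n-1.
\]
\end{theorem}

\begin{corollary}
Let $s=\dim\Sing V$.
\begin{itemize}
\item[(i)] If $\pol(V)>0$, then $n\leq4s+3\pol(V)+1$. In particular, $s\geq n/4-1$ if $V$ is homaloidal.
\item[(ii)] If $V$ is homaloidal and $d>n+1$, then $s\geq n/2-1$.
\item[(iii)] For fixed $s$, only finitely many pairs $(n,d)$ with $n\geq2s+3$ occur for homaloidal hypersurfaces.
\end{itemize}
\end{corollary}

The case $s=0$ has been studied at length. The conjecture stated at the end of Section~3 in [DP] was proved by Dimca [D] for weighted homogeneous singularities and by Huh [Hu2] in general. Theorem~1 gives it back, except for the three pairs $(n,d)=(3,3),(3,4),(4,3)$. Siersma, Steenbrink and Tib\u ar [SST] used the semicontinuity of the spectrum to bound $n$ and $d$ in terms of the polar degree, again for isolated singularities. For $s>0$, Siersma and Tib\u ar [ST1], [ST2] have obtained formulas and lower bounds for the polar degree in terms of local invariants. We know of no earlier bound for $n$ in terms of $s$, even for homaloidal hypersurfaces singular along a curve.

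Two examples explain the hypotheses. The cubic
\[
x_0y_0^2+x_1y_0y_1+x_2y_1^2+z_1^3+\cdots+z_r^3=0
\]
is not a cone and is singular only along a plane, for any $r$, but its polar degree is zero. So the condition $\pol(V)>0$ is needed. Secondly, the quadratic Cremona transformation
\[
(x_0^2:x_0x_1:x_0x_2+x_1^2:\cdots:x_0x_n+x_{n-1}^2)
\]
has a single base point. So Theorem~1 has no analogue for birational maps which are not gradients.

To state the second result, recall that the \emph{minimal exponent} of a hypersurface germ $g=0$ is the negative of the largest root of $b_g(\lambda)/(\lambda+1)$, where $b_g$ is the local Bernstein--Sato polynomial. It is $\infty$ at a smooth point. Let $\me(V)$ be its minimum over the points of $V$. The log canonical threshold of the pair $(\PP^n,V)$ is $\lct(V)=\min(1,\me(V))$, and $V$ has rational singularities if and only if $\me(V)>1$; see [S3], [MP2].

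\begin{theorem}
Assume that $\pol(V)>0$. For every integer $t$ with $0<t<2\me(V)$ one has
\[
\pol(V)\geq\min(dt,\,2n+1)-t-n+1.
\]
In particular, if $V$ is homaloidal, then
\[
\me(V)\leq\frac12\Bigl(\Bigl\lfloor\frac{n}{d-1}\Bigr\rfloor+1\Bigr)\leq\frac{n+d-1}{2d-2}.
\]
\end{theorem}

\begin{corollary}
{\rm(i)} If $\lct(V)>1/2$ and $1\leq\pol(V)\leq n$, then $d\leq n+\pol(V)$. In particular, a homaloidal hypersurface with $\lct(V)>1/2$ has degree at most $n+1$.

{\rm(ii)} A homaloidal hypersurface with rational singularities has degree at most $n/2+1$.
\end{corollary}

The inequality $d\leq n+\pol(V)$ was proved for essential hyperplane arrangements in [DP, Cor.~4]. Some hypothesis is necessary, because for each $n\geq3$ there are irreducible homaloidal hypersurfaces of arbitrarily large degree [CRS], [Hu1].

Theorem~1 also applies to polynomials which are not homogeneous.

\begin{corollary}
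Let $f=f_d+f_{d-1}+\cdots+f_0$ be a polynomial of degree $d\geq3$ on $\C^r$, written as a sum of homogeneous parts. If $\nabla f\colon\C^r\to\C^r$ is birational, then
\[
\dim\{x\in\C^r\mid\nabla f_d(x)=0,\ f_{d-1}(x)=0\}\geq\frac{d-2}{2d-2}\,(r+1)-1.
\]
\end{corollary}

The next statement shows how close our bounds are to the truth.

\begin{proposition}
{\rm(i)} For all $d\geq3$ and $s\geq1$, there is an irreducible homaloidal hypersurface of degree $d$ in $\PP^{2s+1}$ whose singular locus is a linear space $\PP^s$.

{\rm(ii)} For all $s\geq1$, there is an irreducible homaloidal cubic in $\PP^{3s+1}$ whose singular locus is a linear space $\PP^s$.

{\rm(iii)} For all $d\geq3$ and $r\geq1$, there is a homaloidal hypersurface $V$ of degree $d$ in $\PP^n$, $n=(2r-1)(d-1)$, with
\[
\me(V)=r=\frac{n+d-1}{2d-2}.
\]
\end{proposition}

Section~2 describes the twisted cohomology and its Fourier transform. The ideas there are known. For the relation between the Fourier and Radon transforms see Brylinski [B]. The principle that the Fourier transform of a power of $h$ is governed by the gradient map comes from the theory of prehomogeneous vector spaces; see [DG] and, in general, [EKP].

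Section~3 contains the three estimates on which the theorems rest. One of them uses Griffiths' comparison of pole order and Hodge filtration [G], as extended to singular divisors and fractional exponents by Saito and by Musta\c t\u a and Popa [MP1], [MP2]. The Hodge filtration on the Fourier transform of a general monodromic Hodge module has been studied by Chen and Dirks [CD]; we argue directly and do not use their results. Theorems~1 and~3 and their corollaries are deduced in Section~4, and Proposition~6 is proved in Section~5.

\section{Twisted cohomology and the Fourier transform}

Put $W=\C^{n+1}$ and $W^\circ=W\setminus\{h=0\}$, and let $W^*$ be the dual space, with coordinates $\xi_0,\dots,\xi_n$. For $\beta\in\Q$, consider the module over the Weyl algebra
\[
M_\beta=\C[x_0,\dots,x_n,h^{-1}]\,h^{-\beta},
\]
and let $\cL_\beta$ be the rank one local system of its horizontal sections on $W^\circ$. Both depend only on $\beta$ modulo $\Z$.

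We call $\beta$ \emph{generic} if $d\beta\notin\Z$ and neither $\beta$ nor $-\beta$ is congruent modulo $\Z$ to a root of the Bernstein--Sato polynomial of $h$ on $W$. This excludes finitely many classes modulo $\Z$.

For generic $\beta$ the module $M_\beta$ is simple. Indeed, a nonzero submodule coincides with $M_\beta$ over $W^\circ$, and so contains $h^{-\beta+i}$ for some integer $i$. By the functional equation it contains $h^{-\beta+i}$ for all $i$. The same applies to $M_{-\beta}$. Hence, for the inclusion $j\colon W^\circ\to W$, both $Rj_*\cL_\beta[n+1]$ and, by duality, $j_!\cL_\beta[n+1]$ are simple perverse sheaves. Therefore
\begin{equation}\label{clean}
j_!\cL_\beta=Rj_*\cL_\beta.
\end{equation}

For a nonzero $\xi\in W^*$, let $H_\xi\subset\PP^n$ be the hyperplane $\xi=0$, and set
\[
U_\xi=\{x\in W^\circ\mid\xi(x)=1\}\simeq\PP^n\setminus(V\cup H_\xi).
\]
Theorem~1 in [DP] says that $\pol(V)=(-1)^n\chi(U_\xi)$ for general $\xi$.

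\begin{lemma}
For generic $\beta$ and general $\xi$, the natural map
\[
H^n_c(U_\xi,\cL_\beta)\longrightarrow H^n(U_\xi,\cL_\beta)
\]
is an isomorphism between vector spaces of dimension $\pol(V)$.
\end{lemma}

\begin{proof}
Let $\iota\colon U_\xi\to\PP^n$ be the inclusion. We claim that $R\iota_*\cL_\beta$ has zero stalks on $V\cup H_\xi$.

At a point of $V\setminus H_\xi$ this follows from \eqref{clean}, because scaling identifies the pair $(W,\{h=0\})$ locally with the product of its slice $\xi=1$ and a disc. Next, $H_\xi$ is transversal to a Whitney stratification of $V$. Near a point of $H_\xi$, the space $U_\xi$ is therefore topologically a product in which one factor is a punctured disc normal to $H_\xi$. The monodromy of $\cL_\beta$ on this factor is $\exp(\pm2\pi i\,d\beta)\neq1$, and the K\"unneth formula proves the claim.

Thus $H_c^q(U_\xi,\cL_\beta)\simeq H^q(U_\xi,\cL_\beta)$ for all $q$. Since $U_\xi$ is smooth and affine, the first group vanishes for $q<n$ and the second for $q>n$. The remaining dimension is $(-1)^n\chi(U_\xi)=\pol(V)$.
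\end{proof}

The varieties $U_\xi$ are the fibers of the smooth affine morphism
\[
p\colon Z=\{(x,\xi)\in W^\circ\times W^*\mid\xi(x)=1\}\longrightarrow W^*.
\]
Let $K_\beta=\mathcal H^0p_+(\cO_Zh^{-\beta})$ be the top Gauss--Manin module, that is, the module of twisted relative $n$-forms modulo the exact ones. Since $Z$ is the smooth hypersurface of $W^\circ\times W^*$ with equation $\psi=1-\xi(x)=0$, we have
\[
K_\beta=N\Big/\sum_{i=0}^n\partial_{x_i}N,\qquad\text{where}\quad
N=M_\beta[\xi,\psi^{-1}]\big/M_\beta[\xi].
\]
For $u\in M_\beta$ and $r\geq1$, write $[u]_r$ for the class of $u\psi^{-r}$ in $K_\beta$. Taking the residue along $\psi=0$ shows that $[u]_1$ is, up to sign, the class of the relative form $u\,\Omega$, where
\[
\Omega=\sum_{i=0}^n(-1)^ix_i\,dx_0\wedge\cdots\wedge\widehat{dx_i}\wedge\cdots\wedge dx_n.
\]

\begin{lemma}
Assume that $\beta$ is generic and $\pol(V)>0$. Then $K_\beta$ is a simple module over the Weyl algebra of $W^*$, it is torsion free over $\C[\xi]$, and the class of $h^{-\beta}\Omega$ in $K_\beta$ is not zero.
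\end{lemma}

\begin{proof}
Grade $M_\beta$ by giving $h^{-\beta}$ the degree $-d\beta$. Let $u$ be homogeneous, and put $a=\deg u+n+1$, which is not an integer. Expanding $\partial_{x_i}(u\psi^{-1})$ and $\sum_i\partial_{x_i}(x_iu\psi^{-r})$ gives the relations
\begin{equation}\label{rel}
[\partial_{x_i}u]_1+\xi_i[u]_2=0,\qquad(a-r)[u]_r+r[u]_{r+1}=0.
\end{equation}
Moreover $\partial_{\xi_i}[u]_1=[x_iu]_2$. It follows that
\[
[\partial_{x_i}u]_1=(a-1)\,\xi_i[u]_1,\qquad\partial_{\xi_i}[u]_1=-a\,[x_iu]_1.
\]
Define a linear map $\varphi\colon M_\beta\to K_\beta$ by $\varphi(u)=\Gamma(a)[u]_1$ on homogeneous elements. Then
\[
\varphi(\partial_{x_i}u)=\xi_i\varphi(u),\qquad\varphi(x_iu)=-\partial_{\xi_i}\varphi(u).
\]
In other words, $\varphi$ is a morphism from the Fourier transform of $M_\beta$, which is simple, to $K_\beta$. It is surjective, because the classes $[u]_r$ span $K_\beta$ over $\C[\xi]$ and $[u]_r$ is a multiple of $[u]_1$ by \eqref{rel}.

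By generic base change and Lemma~7, $K_\beta$ has generic rank $\pol(V)>0$. Hence $\varphi$ is an isomorphism, $K_\beta$ is simple, and $[h^{-\beta}]_1\neq0$. The $\C[\xi]$-torsion of $K_\beta$ is a proper submodule over the Weyl algebra, so it is zero.
\end{proof}

\section{Three estimates for the Hodge filtration}

Choose a positive integer $b$ with $b\beta\in\Z$. A variety $Y$ over $W^\circ$ has an \'etale cyclic cover $\widetilde Y$ given by $\tau^b=h$, and $H^*(Y,\cL_\beta)$ is an eigenspace for the action of the deck group on $H^*(\widetilde Y,\C)$. In this way it acquires a Hodge filtration. For generic $\beta$ and $\pol(V)>0$, we set
\[
e_\beta(V)=\max\{q\mid F^qH^n(U_\xi,\cL_\beta)\neq0\},\qquad\xi\ \text{general}.
\]
This integer depends only on $\beta$ modulo $\Z$.

We first recall what we need from Saito's theory [S1], [S2]. By a \emph{Hodge summand} on a smooth variety $Y$ we mean an eigenspace, for a finite cyclic group of automorphisms of a mixed Hodge module, in the underlying filtered left $\mathcal D_Y$-module. Functors are applied to the mixed Hodge module, and the eigenspace is taken afterwards. Thus $\cO_Zh^{-\beta}$ is a Hodge summand whose filtration jumps only at the index $0$, and $K_\beta$ is a Hodge summand on $W^*$. For a variation of mixed Hodge structure the indexing is $F_{-q}=F^q$. For a nonzero Hodge summand $\cM$ on $Y$, put
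\[
\nu(\cM)=\dim Y-\min\{k\mid F_k\cM\neq0\}.
\]
The Tate twist satisfies $\nu(\cM(-1))=\nu(\cM)+1$.

\smallskip
(H1) Morphisms of mixed Hodge modules are strict for $F$. So if an equivariant morphism induces an injection $\cM\to\cN$ of Hodge summands, then $\nu(\cM)\leq\nu(\cN)$.

\smallskip
(H2) Let $j$ be the inclusion of the complement of a hypersurface in a smooth variety. The filtration on $j_*\cM$ depends only on the filtered module $\cM$, and $\nu(j_*\cM)=\nu(\cM)$. Both facts are read off from the formula
\[
F_k(j_*\cM)=\sum_{i\geq0}\partial_v^{\,i}\bigl(\mathcal V^0(j_*\cM)\cap j_*F_{k-i}\cM\bigr).
\]
Here a graph embedding has been used to make the local equation of the hypersurface a coordinate $v$, and $\mathcal V$ is the Kashiwara--Malgrange filtration; see [S1, 3.2.2--3.2.3] and [S2, 2.8]. The functor $j_*$ commutes with external products, which carry the product filtration.

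\smallskip
(H3) For a projection $f\colon\PP^r\times Y\to Y$, the sheaf $F_k\mathcal H^0f_*\cM$ is the image of $R^0f_*$ of the relative de Rham subcomplex
\[
F_k\cM\to\Omega^1_{\PP^r}\otimes F_{k+1}\cM\to\cdots\to\Omega^r_{\PP^r}\otimes F_{k+r}\cM,
\]
whose last term is placed in degree $0$. Hence $\nu(\mathcal H^0f_*\cM)\leq\nu(\cM)$, and a global section of $\Omega^r_{\PP^r}\otimes F_k\cM$ defines a section of $F_{k-r}\mathcal H^0f_*\cM$.

\smallskip
(H4) Let $g=0$ be a reduced hypersurface in a smooth variety, with minimal exponent $\me(g)$. If $\beta$ is a rational number, not an integer, and $0<\beta\leq\me(g)$, then
\[
g^{-\beta}\in F_{\fl\beta}\bigl(\cO[g^{-1}]\,g^{-\beta}\bigr).
\]
This is the theorem of Musta\c t\u a and Popa [MP2, Cor.~C] that, for $0<\alpha\leq1$, the Hodge ideal $I_k(\alpha\operatorname{div}g)$ is trivial if and only if $k+\alpha\leq\me(g)$. For a coordinate $v$ and any $\gamma\in\Q\setminus\Z$, it gives $v^{-\gamma}\in F_{\max(0,\fl\gamma)}$.

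\smallskip
For the rest of this section, $\beta$ is generic and $\pol(V)>0$. Let $S\subset W^*$ be the complement of a hypersurface, so small that over $S$ the module $K_\beta$ is an eigenspace in the variation of mixed Hodge structure with fibers $H^n(\widetilde U_\xi,\Q)$.

\begin{lemma}
One has $\nu(K_\beta)=n+1+e_\beta(V)$.
\end{lemma}

\begin{proof}
By definition $\nu(K_\beta|_S)=n+1+e_\beta(V)$, and clearly $\nu(K_\beta)\geq\nu(K_\beta|_S)$. Let $j\colon S\to W^*$ be the inclusion. The adjunction map $K_\beta\to j_*(K_\beta|_S)$ is injective, since $K_\beta$ is torsion free by Lemma~8. So (H1) and (H2) give the opposite inequality.
\end{proof}

The first estimate is an upper bound.

\begin{proposition}
One has $e_\beta(V)+e_{-\beta}(V)\leq n+\pol(V)-1$.
\end{proposition}

\begin{proof}
Take $\xi$ general, and let $e'$ be the least $q$ such that $\operatorname{Gr}_F^qH^n(U_\xi,\cL_\beta)\neq0$. The isomorphism in Lemma~7 is induced by a morphism of mixed Hodge structures, so it is a filtered isomorphism. Poincar\'e duality on $\widetilde U_\xi$ then makes $\operatorname{Gr}_F^qH^n(U_\xi,\cL_\beta)$ dual to $\operatorname{Gr}_F^{n-q}H^n(U_\xi,\cL_{-\beta})$. Hence $e'=n-e_{-\beta}(V)$.

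By Lemma~8, the flat bundle $K_\beta|_S$ is irreducible. Suppose that $\operatorname{Gr}_F^q=0$ for some $q$ with $e'<q<e_\beta(V)$. Then $F^{q+1}=F^q$ is a nonzero proper subbundle, and it is flat by Griffiths transversality. This is a contradiction. So every $q$ between $e'$ and $e_\beta(V)$ occurs, and Lemma~7 gives $\pol(V)\geq e_\beta(V)-e'+1$.
\end{proof}

The second estimate comes from the poles of a single differential form.

\begin{proposition}
If $0<\beta\leq\me(V)$, then
\[
e_\beta(V)\geq\min(n,\fl{d\beta})-\fl\beta.
\]
\end{proposition}

\begin{proof}
The map $(x,\xi)\mapsto([x],\xi)$ identifies $Z$ with the complement of the hypersurface $h(x)\xi(x)=0$ in $\PP^n\times W^*$. Let $j$ be this open embedding and $\cN=j_*(\cO_Zh^{-\beta})$. Then $K_\beta=\mathcal H^0f_*\cN$, where $f$ is the projection to $W^*$.

Consider the chart $x_0=1$ of $\PP^n$, with affine coordinates $y_1,\dots,y_n$; the other standard charts are treated in the same way. Put
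\[
g(y)=h(1,y),\qquad v=\xi_0+\xi_1y_1+\cdots+\xi_ny_n.
\]
The functions $y_1,\dots,y_n,v,\xi_1,\dots,\xi_n$ are coordinates on $\C^n\times W^*$. The point of $Z$ over $(y,\xi)$ has $x=(1,y)/v$. Hence, on $Z$,
\[
h^{-\beta}=g^{-\beta}v^{d\beta},\qquad
h^{-\beta}\Omega=g^{-\beta}v^{d\beta-n-1}\,dy_1\wedge\cdots\wedge dy_n.
\]
In these coordinates, (H2) shows that $\cN$ is the filtered external product
\[
\cO[g^{-1}]\,g^{-\beta}\ \boxtimes\ \cO[v^{-1}]\,v^{d\beta}\ \boxtimes\ \cO_{\C^n}.
\]
We apply (H4) to the first two factors. Since $d\beta\notin\Z$, we have $\fl{n+1-d\beta}=n-\fl{d\beta}$. Therefore $h^{-\beta}\Omega$ is a global section of $\Omega^n_{\PP^n}\otimes F_k\cN$, where
\[
k=\fl\beta+\max(0,\,n-\fl{d\beta}).
\]
By (H3) its class lies in $F_{k-n}K_\beta$, and by Lemma~8 this class is not zero. So $\nu(K_\beta)\geq2n+1-k$. Lemma~9 now gives $e_\beta(V)\geq n-k$, which is the claim.
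\end{proof}

The third estimate allows us to pass to a linear section which avoids the singular locus.

\begin{proposition}
Let $n\geq2$, and let $L\subset W$ be a linear hyperplane. Assume that $h|_L$ is nonzero and reduced, that $V'=V\cap\PP(L)$ has positive polar degree, and that $\beta$ is generic for $h|_L$ as well. Then
\[
e_\beta(V')\leq e_\beta(V).
\]
\end{proposition}

\begin{proof}
Let $p'\colon Z'\to L^*$ and $K'_\beta$ be the objects associated to $h|_L$, and let $\pi\colon W^*\to L^*$ be the restriction map. Choose a splitting $W^*=L^*\times\C$. We claim that there is an isomorphism of Hodge summands
\begin{equation}\label{section}
K'_\beta(-1)\simeq\mathcal H^0\pi_*K_\beta.
\end{equation}

The condition $x\in L$ defines a smooth divisor $Z_0=Z'\times\C$ in $Z$. Let $Z_1$ be its complement. For $x\notin L$, a linear form on $L$ has exactly one extension $\xi$ with $\xi(x)=1$. So, as a variety over $L^*$,
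\[
Z_1\simeq(W^\circ\setminus L)\times L^*.
\]
Let $\ell$ be an equation of $L$. The map $x\mapsto(x/\ell(x),\ell(x))$ identifies $W^\circ\setminus L$ with $U_\ell\times\C^*$. The monodromy of $\cL_\beta$ on the factor $\C^*$ is nontrivial, since $d\beta\notin\Z$. Thus $H^*(W^\circ\setminus L,\cL_\beta)=0$, and the direct image of $\cL_\beta$ from $Z_1$ to $L^*$ vanishes.

On the cyclic cover $\widetilde Z$ we have the equivariant Gysin triangle of complexes of mixed Hodge modules
\[
i_*\Q^H_{\widetilde Z_0}(-1)[-2]\longrightarrow\Q^H_{\widetilde Z}\longrightarrow j_*\Q^H_{\widetilde Z_1}\xrightarrow{\ +1\ }.
\]
Shift it by $\dim Z=2n+1$, push it forward to $L^*$, and take the eigenspaces corresponding to $\cL_\beta$ in the long exact sequence of cohomology modules. The third term contributes nothing. Since $Z_0=Z'\times\C$ and $\dim Z'=2n-1$, the first term contributes $K'_\beta(-1)$ in degree $0$. The second contributes $\mathcal H^0(\pi p)_*(\cO_Zh^{-\beta})$. This is $\mathcal H^0\pi_*K_\beta$, because $p$ and $\pi$ are affine and their direct images are therefore right $t$-exact. The resulting isomorphism is filtered by (H1), which proves \eqref{section}.

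The map $\pi$ is the open embedding $L^*\times\C\to L^*\times\PP^1$ followed by a projection. So \eqref{section}, (H2) and (H3) give $\nu(K'_\beta)+1\leq\nu(K_\beta)$. By Lemma~9, the two sides are $n+1+e_\beta(V')$ and $n+1+e_\beta(V)$.
\end{proof}

\section{Lower bounds for the polar degree}

Both theorems use the following choice of exponents. Let $t$ be a positive integer. Given finitely many polynomials, there are rational numbers $\beta$ arbitrarily close to $t/2$ which are generic for all of them. Then $\beta'=t-\beta$ is generic too, and
\begin{equation}\label{floors}
\fl\beta+\fl{\beta'}=t-1,\qquad\fl{d\beta}+\fl{d\beta'}=dt-1.
\end{equation}
Since $\beta'\equiv-\beta$ modulo $\Z$, Proposition~10 reads
\begin{equation}\label{main}
\pol(V)\geq e_\beta(V)+e_{\beta'}(V)-n+1.
\end{equation}

\begin{proof}[Proof of Theorem 1]
Since $h$ is reduced, $1\leq m\leq n$. Choose a general flag $\PP^m\subset\PP^{m+1}\subset\cdots\subset\PP^n$, and put $V_r=V\cap\PP^r$. By Bertini's theorem every $V_r$ is reduced, and $V_m$ is smooth, because $\PP^m$ does not meet $\Sing V$.

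Each $V_r$ has positive polar degree. Indeed, take $x\in W^\circ$ at which the Hessian form of $h$ is nondegenerate. Its value on $(x,x)$ is $d(d-1)h(x)\neq0$. So $x$ lies in a subspace of dimension $r+1$ on which this form is nondegenerate. The restriction of $h$ to that subspace has nonzero Hessian determinant, and this is an open condition on the subspace.

Let $t=\fl{2m/d}+1$, so that $dt/2>m$. Choose $\beta$ generic for all the $V_r$, and so close to $t/2$ that $d\beta>m$ and $d\beta'>m$. As $\me(V_m)=\infty$, Propositions~12 and~11 give
\[
e_\beta(V)\geq e_\beta(V_m)\geq m-\fl\beta,
\]
and likewise $e_{\beta'}(V)\geq m-\fl{\beta'}$. By \eqref{floors} and \eqref{main},
\[
\pol(V)\geq2m-(t-1)-n+1,
\]
which is the first assertion.

If $\pol(V)=1$, it implies $2m(d-1)/d\leq n$. Hence
\[
\dim\Sing V=n-1-m\geq\frac{d-2}{2d-2}\,n-1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary 2]
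(i) Since $d\geq3$, Theorem~1 gives $4m/3\leq n+\pol(V)-1$. Substitute $m=n-1-s$.

(ii) If $s<n/2-1$, then $2m\geq n+1$. The function $r\mapsto r-\fl{r/d}$ is nondecreasing on the integers, and its value at $n+1$ is $n+1$ when $d>n+1$. So Theorem~1 gives $\pol(V)\geq2$.

(iii) By (i) and (ii), such pairs satisfy $n\leq4s+4$ and $d\leq n+1$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Choose a generic $\beta$ so close to $t/2$ that $\beta$ and $\beta'$ lie in the interval $(0,\me(V))$ and $|d\beta-dt/2|<1/2$. If $dt\leq2n+1$, then $\fl{d\beta}$ and $\fl{d\beta'}$ are at most $n$. If $dt\geq2n+2$, they are at least $n$. In both cases, \eqref{floors} shows that
\[
\min(n,\fl{d\beta})+\min(n,\fl{d\beta'})=\min(dt,2n+1)-1.
\]
Proposition~11 now gives $e_\beta(V)+e_{\beta'}(V)\geq\min(dt,2n+1)-t$, and the first assertion follows from \eqref{main}.

Suppose that $V$ is homaloidal, and take $t=\fl{n/(d-1)}+1$. Then $dt-t>n$. Since $d\geq3$, we also have $t\leq n$, that is, $2n+1-t>n$. If $t<2\me(V)$, the first assertion would give $\pol(V)\geq2$. Hence $\me(V)\leq t/2$.
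\end{proof}

\begin{proof}[Proof of Corollary 4]
(i) Theorem~3 applies with $t=1$, and yields
\[
\min(d,2n+1)\leq n+\pol(V)\leq2n.
\]
So the minimum is $d$.

(ii) Here $\me(V)>1$, and Theorem~3 forces $\fl{n/(d-1)}\geq2$.
\end{proof}

For explicit computations it is convenient to use the affine map $\nabla h\colon W\to W^*$. Its components are homogeneous of degree $d-1$, so
\begin{equation}\label{affine}
\deg(\nabla h)=(d-1)\pol(V).
\end{equation}

\begin{proof}[Proof of Corollary 5]
Consider the hypersurface $V\subset\PP^{r+1}$ defined by
\[
h(x,w,u)=w^df(x/w)+uw^{d-1}.
\]
This polynomial is irreducible, being linear in $u$ with coprime coefficients. We solve $\nabla h=\xi$ for general $\xi$. The equation for $\partial h/\partial u$ gives $d-1$ values of $w$. For each of them, the equation for $\nabla_xh=w^{d-1}(\nabla f)(x/w)$ determines $x$, and then the equation for $\partial h/\partial w$ determines $u$. By \eqref{affine}, $V$ is homaloidal.

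Its singular locus is given by $w=0$, $\nabla f_d(x)=0$ and $f_{d-1}(x)=0$, with $u$ arbitrary. The dimension of this projective variety is that of the affine set in the statement, so Theorem~1 applies.
\end{proof}

\section{Homaloidal hypersurfaces with few or mild singularities}

The first two families below have triangular gradient maps. For earlier constructions of homaloidal hypersurfaces of large degree, see [CRS], [FM] and [Hu1].

\begin{proof}[Proof of Proposition 6]
(i) Take
\[
h=\sum_{i=1}^sy_i^d+w^{d-2}\sum_{i=1}^sx_iy_i+uw^{d-1},
\]
an irreducible polynomial in $2s+2$ variables. For a general value of $\nabla h$, the derivative in $u$ gives $d-1$ choices for $w$. The derivatives in $x$, in $y$ and in $w$ then determine $y$, $x$ and $u$, in this order. So $V$ is homaloidal by \eqref{affine}.

At a singular point, the derivative in $u$ gives $w=0$, and then the derivatives in $y$ give $y=0$. Conversely, all derivatives vanish when $w=0$ and $y=0$. Hence $\Sing V$ is the space $\PP^s$ with coordinates $x_1,\dots,x_s,u$.

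\smallskip
(ii) Take
\[
h=\sum_{i=1}^s(y_i^3+y_iz_i^2)+w\sum_{i=1}^sx_iy_i+uw^2,
\]
an irreducible cubic in $3s+2$ variables. Its derivatives in $u,x_i,z_i,y_i,w$ are
\[
w^2,\qquad wy_i,\qquad2y_iz_i,\qquad3y_i^2+z_i^2+wx_i,\qquad\textstyle\sum_ix_iy_i+2uw.
\]
General values of these determine $w$ up to sign, and then $y,z,x,u$ uniquely. They all vanish if and only if $w=0$ and $y=z=0$.

\smallskip
(iii) For $r=1$, take $h=x_0\cdots x_{d-1}$. Now let $r\geq2$. We use $d-1$ colors $a=1,\dots,d-1$, and put $c(1)=1$ and $c(i)=2$ for $2\leq i\leq r$. Introduce variables $y_{ia}$, of color $a$, for $1\leq i\leq r$ and $a\neq c(i)$. Every color occurs. Put $Y_i=\prod_{a\neq c(i)}y_{ia}$.

Select one variable of each color, and let $q_1$ be their product. For each variable that was not selected, form the monomial obtained by substituting it for the factor of the same color in $q_1$. Together with $q_1$, this gives monomials $q_1,\dots,q_\rho$ of degree $d-1$, where
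\[
\rho=1+r(d-2)-(d-1)=(r-1)(d-2).
\]
The map $q=(q_1,\dots,q_\rho)$ is a submersion on the torus where no $y_{ia}$ vanishes. Its fiber over a point of $(\C^*)^\rho$ is parametrized bijectively by
\begin{equation}\label{torus}
y_{ia}=\kappa_{ia}\tau_a,\qquad\tau_1\cdots\tau_{d-1}=1,
\end{equation}
for suitable nonzero constants $\kappa_{ia}$. Set
\[
h=\sum_{i=1}^rz_iz_i'Y_i+\sum_{k=1}^\rho x_kq_k(y).
\]
This polynomial has degree at most one in each variable, so it is reduced. The number of variables is $2r+r(d-2)+\rho=(2r-1)(d-1)+1$.

Prescribe general values $\xi,\eta,\zeta,\zeta'$ for the derivatives in $x,y,z,z'$. Then $q(y)=\xi$, $z_i'=\zeta_i/Y_i$ and $z_i=\zeta_i'/Y_i$. The remaining equations become
\[
\sum_kx_k\,dq_k=d\Phi,\qquad\text{where}\quad
\Phi(y)=\sum_{i,a}\eta_{ia}y_{ia}+\sum_i\frac{\zeta_i\zeta_i'}{Y_i}.
\]
So the solutions correspond bijectively to the critical points of $\Phi$ on the fiber \eqref{torus}, the $x_k$ being the Lagrange multipliers. On this fiber $1/Y_i$ is a constant multiple of $\tau_{c(i)}$. Hence $\Phi=\sum_aA_a\tau_a$, and all the $A_a$ are nonzero for general $\eta$. The critical points are given by $A_a\tau_a=\lambda$ for all $a$, with $\lambda^{d-1}=\prod_aA_a$. There are $d-1$ of them, so $V$ is homaloidal.

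It remains to compute the minimal exponent. The restriction of $h$ to $x=0$ is a sum of $r$ reduced monomials in disjoint sets of variables, each of which has minimal exponent $1$. By the Thom--Sebastiani formula [S4], the sum has minimal exponent $r$ at the origin. The minimal exponent does not increase under restriction to a smooth subvariety, and it is lower semicontinuous as a function of the point [MP2, Th.~E]. So the minimal exponent of $h$ is at least $r$ near the origin, and hence everywhere, by homogeneity. Thus $\me(V)\geq r$, and Theorem~3 gives equality.
\end{proof}

\begin{remark}
(i) Let $n\geq3$ be odd and $d>n+1$. By Corollary~2(ii) and Proposition~6(i), the least dimension of the singular locus of a homaloidal hypersurface of degree $d$ in $\PP^n$ is exactly $(n-1)/2$.

(ii) For fixed $d$, let $\sigma_d$ be the lower limit of $(\dim\Sing V)/n$ over homaloidal hypersurfaces of degree $d$, as $n\to\infty$. We have shown that
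\[
\frac{d-2}{2d-2}\leq\sigma_d\leq\frac12,\qquad\frac14\leq\sigma_3\leq\frac13.
\]
In particular $\sigma_d$ tends to $1/2$, and it does depend on $d$. We have not determined its exact value. Nor do we expect the linear dependence on $\pol(V)$ in Theorems~1 and~3 to be optimal when the polar degree is large.
\end{remark}

\end{document}
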